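\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{esint}
\usepackage[a4paper, total={6.2in, 9in}, centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\diam}{diam}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}

\title[Round points without pinching]{Contraction to a round point by high powers of curvature, without pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the flow by $H^\alpha$ contracts every closed strictly convex hypersurface in $\mathbb{R}^{n+1}$ to a round point if $1<\alpha\leq\alpha_n$, where $\alpha_n>1+2/n$ is explicit. The same is true for a class of inverse-concave speeds which includes $|A|^2$ in dimensions $n\leq 7$, and $\trace A^p$ for every $p>1$ in dimensions $n\leq 4$. We also prove convergence under the flow by $H^\alpha$ whenever $\alpha$ is large compared to the isoperimetric ratio of the initial hypersurface. In dimensions $n\geq 3$, earlier results for these flows assumed curvature pinching or rotational symmetry.
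\end{abstract}

\maketitle

\section{Introduction}

Differential Harnack inequalities are among the main tools for determining the shape of singularities in curvature flows. Hamilton proved one for convex solutions of the mean curvature flow \cite{Hamilton}, and Chow for flows by powers of the Gauss curvature \cite{Chow}. Andrews showed that one holds for closed convex hypersurfaces moving by any positive power of an inverse-concave curvature function \cite{Andrews_Harnack}.

When the speed is homogeneous of degree one in the principal curvatures, singularities are by now quite well understood. For large classes of speeds, closed convex hypersurfaces contract to round points \cite{Huisken, Andrews_Euclidean, Andrews_Pinching}. Lynch extended the Harnack inequality to noncompact solutions \cite{Lynch}, and this led to a classification of two-convex singularities \cite{CLV}.

When the degree of homogeneity $\alpha$ exceeds one, the Harnack inequality is still available, but the first question about singularities has remained open: does every closed convex hypersurface become round? The model case is the flow by $H^\alpha$. Schulze proved that this flow contracts convex hypersurfaces to points \cite{Schulze_point}, and that the limiting shape is round if the initial principal curvatures are sufficiently pinched \cite{Schulze_round}. Pinching results for other speeds were obtained in \cite{Alessandroni_Sinestrari, Andrews_McCoy}. The pinching required becomes more severe as $\alpha$ increases.

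Without pinching much less is known. For surfaces there are monotone functions of the two principal curvatures. These give convergence for the Gauss curvature flow \cite{Andrews_Firey}, for the speed $|A|^2$ \cite{Schnurer}, and for $H^\alpha$ with $1\leq\alpha\leq 5$ (see the appendix to \cite{Schulze_round}, by Schn\"urer and Schulze). In higher dimensions, powers of the Gauss curvature have been treated using an entropy and the classification of shrinking solitons \cite{Guan_Ni, AGN, BCD}. The closed convex shrinking solitons of the flow by $H^\alpha$ are also known to be spheres when $\alpha\geq 1$ \cite{Gao_Li_Ma}, but no entropy is known which forces a solution to approach a soliton. Li, Wang and Wu proved convergence for rotationally symmetric hypersurfaces and a range of exponents \cite{Li_Wang_Wu}. The ancient solutions of Risa and Sinestrari \cite{Risa_Sinestrari} show that a solution can spend an arbitrarily long time close to a shrinking cylinder.

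In this paper we prove convergence to a round point, in all dimensions, with no pinching or symmetry assumption. To our knowledge, for $n\geq 3$ this was not previously known for any power $\alpha>1$ of the mean curvature.

\subsection{Main results}
Let $\gamma:\mathbb{R}^n_+\to(0,\infty)$ be smooth, symmetric and homogeneous of degree one, with positive partial derivatives and $\gamma(1,\dots,1)=1$. We assume throughout that $\gamma$ is inverse-concave, meaning that
\[\gamma_*(r_1,\dots,r_n):=\gamma(r_1^{-1},\dots,r_n^{-1})^{-1}\]
is concave. Given $\alpha>1$, we consider closed hypersurfaces $M_t=\partial\Omega_t$ in $\mathbb{R}^{n+1}$, $n\geq 2$, which move by
\begin{equation}\label{flow}
\partial_t X=-G^\alpha\nu,\qquad G=\gamma(\lambda).
\end{equation}
Here $\nu$ is the outward unit normal and $\lambda=(\lambda_1,\dots,\lambda_n)$ are the principal curvatures. We call $M_0$ strictly convex if it is smooth and all $\lambda_i$ are positive. Such a hypersurface gives rise to a smooth strictly convex solution on a maximal time interval $[0,T)$, and $T<\infty$. We write
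\[\sigma(t):=\big((1+\alpha)(T-t)\big)^{\frac{1}{1+\alpha}}\]
for the radius of the sphere which becomes extinct at time $T$. The solution \emph{converges to a round point} if there is a point $p$ such that $\sigma(t)^{-1}(M_t-p)$ converges smoothly to the unit sphere as $t\to T$.

For $x\in M_t$, the \emph{enclosing radius} $R(x,t)$ is the radius of the smallest closed ball which contains $\Omega_t$ and has $x$ on its boundary. We set
\[\kappa_\alpha:=\Big(1-\frac{1}{\alpha}\Big)\Big(1-\frac{1}{2\alpha}\Big).\]

\begin{theorem}\label{main}
Let $\alpha>1$, and suppose that
\begin{equation}\label{speed condition}
\gamma(\lambda)\geq\kappa_\alpha\max_i\lambda_i\qquad\text{for all }\lambda\in\mathbb{R}^n_+.
\end{equation}
Then, for every closed strictly convex $M_0$, the quantity
\begin{equation}\label{monotone quantity}
\max_{M_t}\,G^\alpha\Big(R-\frac{1}{G}\Big)
\end{equation}
is nonincreasing under \eqref{flow}, and the solution converges to a round point.
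\end{theorem}

The hypothesis \eqref{speed condition} concerns only the speed, and places no restriction on the initial data. For $\gamma=H/n$ it reads $n\kappa_\alpha\leq 1$. Since constant factors in the speed can be absorbed by rescaling time, we obtain the following.

\begin{corollary}\label{mean curvature}
Suppose that
\[1<\alpha\leq\alpha_n:=\frac{3n+\sqrt{n^2+8n}}{4(n-1)}.\]
Then every closed strictly convex hypersurface in $\mathbb{R}^{n+1}$ converges to a round point under the flow by $H^\alpha$.
\end{corollary}

One has $\alpha_n>1+2/n$; for example $\alpha_3\approx 1.84$ and $\alpha_4\approx 1.58$.

Our second theorem concerns large exponents, for which the known pinching conditions are most restrictive. For a convex body $\Omega$ with boundary $M$ we define
\[\cI(\Omega):=\frac{|M|^{n+1}}{(n+1)^{n+1}|B_1|\,|\Omega|^{n}}.\]
By the isoperimetric inequality $\cI\geq 1$, with equality only for balls.

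\begin{theorem}\label{large}
There is a constant $C=C(n)$ with the following property. If $M_0=\partial\Omega_0$ is closed and strictly convex, and
\[\alpha\geq C\,\cI(\Omega_0)^5,\]
then $\cI(\Omega_t)$ is nonincreasing under the flow by $H^\alpha$, and the solution converges to a round point.
\end{theorem}

Together, the two methods give a statement which is uniform in the exponent and involves no bound on the initial curvature.

\begin{corollary}\label{all exponents}
There is a constant $\varepsilon=\varepsilon(n)>0$ such that, if $M_0=\partial\Omega_0$ is closed and strictly convex with $\cI(\Omega_0)\leq 1+\varepsilon$, then the flow by $H^\alpha$ converges to a round point for every $\alpha>1$.
\end{corollary}

These results do not settle the problem for $H^\alpha$ completely. For a general convex $M_0$ they leave open the bounded range $\alpha_n<\alpha<C\,\cI(\Omega_0)^5$. When $n=2$, the range $\alpha\leq 5$ of \cite{Schulze_round} is larger than that of Corollary~\ref{mean curvature}.

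\subsection{Examples}
For $p\geq 1$ the power mean $\gamma(\lambda)=(\frac1n\sum_i\lambda_i^p)^{1/p}$ is inverse-concave, and \eqref{speed condition} holds if $n^{-1/p}\geq\kappa_\alpha$. Since $\kappa_2=3/8$, Theorem~\ref{main} applies to the speed $|A|^2$ in all dimensions $n\leq 7$. This extends Schn\"urer's theorem for surfaces \cite{Schnurer}.

In general $\kappa_\alpha\leq e^{-3/(2\alpha)}$, so it suffices that $p\geq\frac23\alpha\log n$. Taking $\alpha=p$, we see that Theorem~\ref{main} applies to the speed $\trace A^p$ for every $p>1$ when $n\leq 4$. Taking $p$ large, we obtain speeds of any prescribed degree $\alpha>1$, in any dimension, which contract all strictly convex hypersurfaces to round points.

Every convex $\gamma$ is inverse-concave and satisfies $\gamma\geq H/n$. Hence Theorem~\ref{main} applies to $\gamma^\alpha$ for all convex $\gamma$ when $1<\alpha\leq\alpha_n$.

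\subsection{Methods}
Products of the speed with radii of curvature have been used for surfaces in \cite{Andrews_Firey, Schulze_round}, and for solitons in \cite{BCD}. The quantity \eqref{monotone quantity} is of this kind, but with the largest radius of curvature replaced by the enclosing radius. Tangent balls were brought into the maximum principle by Andrews \cite{Andrews_noncollapsing}, and were used for fully nonlinear flows of degree one in \cite{ALM, Andrews_Langford}. Brendle observed that their curvatures satisfy an inequality with a favourable gradient term \cite{Brendle}; see also \cite{Langford_Lynch}. Proposition~\ref{evolution of R} is a version of these computations for speeds of any degree.

The new observation is that this gradient term solves a difficulty specific to $\alpha>1$. The evolution of $G^\alpha R$ contains a bad reaction term, which is cancelled by subtracting $G^{\alpha-1}$. The price is a bad gradient term, and the gradient term of the enclosing radius absorbs it in every direction. Remark~\ref{why nonlocal} explains why the largest radius of curvature does not do this.

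Theorem~\ref{large} rests on an integral inequality for convex hypersurfaces (Proposition~\ref{Gage}), which plays the role of Gage's inequality for curves \cite{Gage}. Schulze showed that for large $\alpha$ an isoperimetric \emph{difference} is monotone \cite{Schulze_isoperimetric}; to obtain roundness we need the ratio.

In both theorems we first prove that the rescaled solution approaches a sphere in the Hausdorff sense. The Harnack inequality then improves this to convergence of the speed, and smooth convergence follows.

\section{The Gauss map parameterization}\label{sec Gauss}

Let $h(\cdot,t):S^n\to\mathbb{R}$ be the support function of $\Omega_t$. In Sections~\ref{sec Gauss}--\ref{sec convergence}, $g$ and $\nabla$ denote the metric and connection of the unit sphere, and all functions are regarded as functions of $(\nu,t)$. The point of $M_t$ with normal $\nu$ is $X=h\nu+\nabla h$. In an orthonormal frame,
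\[\nabla_kX=r_{kl}e_l,\qquad r_{kl}:=\nabla_k\nabla_lh+hg_{kl}.\]
The tensor $\nabla r$ is totally symmetric. The eigenvalues $r_1\geq\dots\geq r_n>0$ of $r$ are the reciprocals of the principal curvatures. We write
\[\rho:=\gamma_*(r)=G^{-1},\qquad F:=G^\alpha=\rho^{-\alpha},\qquad \Phi(r):=-\gamma_*(r)^{-\alpha}.\]
The function $\Phi$ is increasing and concave on the positive-definite symmetric matrices, and \eqref{flow} is equivalent to
\begin{equation}\label{support flow}
\partial_th=\Phi(r)=-F.
\end{equation}
Let
\[a^{kl}:=\frac{\partial\Phi}{\partial r_{kl}},\qquad \cL:=a^{kl}\nabla_k\nabla_l,\qquad \cT:=a^{kl}g_{kl},\qquad |\nabla u|_a^2:=a^{kl}\nabla_ku\nabla_lu.\]
If $r$ is diagonal then so is $a$, and we denote its entries by $a_k$.

Since $\gamma_*$ is concave, symmetric and homogeneous with $\gamma_*(1,\dots,1)=1$, we have $\sum_i\partial_i\gamma_*\geq 1$ and $\gamma_*(r)\leq\frac1n\trace r$. Therefore
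\begin{equation}\label{algebra}
a^{kl}r_{kl}=\alpha F,\qquad \cT\rho\geq\alpha F,\qquad r_n\leq\rho\leq\tfrac1n\trace r\leq r_1.
\end{equation}
If $r$ is diagonal and $B$ is symmetric, then (see \cite{Andrews_Pinching})
\[\ddot\Phi(B,B)=\sum_{i,j}\frac{\partial^2\Phi}{\partial r_i\partial r_j}B_{ii}B_{jj}+2\sum_{i<j}\frac{a_i-a_j}{r_i-r_j}B_{ij}^2,\]
where the quotients are interpreted as limits when $r_i=r_j$. By concavity, the first sum and each of the quotients are nonpositive. Hence
\begin{equation}\label{second derivative}
\ddot\Phi(B,B)\leq 2\sum_{j:\,r_j<r_1}\frac{a_1-a_j}{r_1-r_j}B_{1j}^2.
\end{equation}

Differentiating \eqref{support flow} and commuting derivatives gives the standard equations (see \cite{AMZ})
\begin{align}
(\partial_t-\cL)F&=\cT F,\label{evolution F}\\
(\partial_t-\cL)r_{ij}&=\ddot\Phi(\nabla_ir,\nabla_jr)-\cT r_{ij}+(\alpha-1)Fg_{ij}.\label{evolution r}
\end{align}
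By \eqref{evolution F}, $\max\rho$ is nonincreasing. As long as the eigenvalues of $r$ lie in a compact subset of $(0,\infty)$, equation \eqref{support flow} is concave and uniformly parabolic. Krylov's estimate \cite{Krylov} and the Schauder estimates then bound all higher derivatives of $h$. In particular, this cannot be the case on all of $[0,T)$.

We write $R_-(t)$ and $R_+(t)$ for the inradius and circumradius of $\Omega_t$. If the solution contracts to a point at time $T$, then comparison with shrinking spheres gives
\begin{equation}\label{sphere comparison}
R_-(t)\leq\sigma(t)\leq R_+(t).
\end{equation}

Finally, Andrews' Harnack inequality \cite{Andrews_Harnack} states that $t^{\alpha/(1+\alpha)}F(\nu,t)$ is nondecreasing in $t$ for each fixed $\nu$. Integrating \eqref{support flow}, we obtain
\begin{equation}\label{Harnack}
\Big(1-\frac st\Big)\frac{h(\nu,t-s)-h(\nu,t)}{s}\leq F(\nu,t)\leq\Big(1+\frac st\Big)\frac{h(\nu,t)-h(\nu,t+s)}{s}
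\end{equation}
whenever $0<s<t$ and $t+s<T$.

\section{Evolution of the enclosing radius}

The ball of radius $b$ which is tangent to $M_t$ at $X(\nu)$, with the same outward normal, has support function
\[\omega\mapsto\langle X(\nu),\omega\rangle+b\,(1-\langle\nu,\omega\rangle).\]
Consequently,
\begin{equation}\label{definition R}
R(\nu)=\sup_{\omega\in S^n\setminus\{\nu\}}\frac{h(\omega)-\langle X(\nu),\omega\rangle}{1-\langle\nu,\omega\rangle}.
\end{equation}

\begin{lemma}\label{properties of R}
The function $R$ is continuous on $S^n\times[0,T)$, and satisfies
\[R_+\leq R,\qquad r_1\leq R\leq\max_{S^n}r_1.\]
If the supremum in \eqref{definition R} is not attained, then $R(\nu)=r_1(\nu)$. If $R(\nu)=r(e,e)$ for a unit vector $e\in T_\nu S^n$, then $(\nabla_er)(e,e)=0$.
\end{lemma}

\begin{proof}
The inequality $R_+\leq R$ is clear. Let $\omega(s)=\nu\cos s+e\sin s$ and $u(s)=h(\omega(s))-\langle X(\nu),\omega(s)\rangle$. Then $u''+u=r(\omega',\omega')$ and $u(0)=u'(0)=0$. For $0<|s|\leq\pi$, the quotient in \eqref{definition R} therefore equals
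\[\frac{\int_0^s\sin(s-\tau)\,r(\omega'(\tau),\omega'(\tau))\,d\tau}{\int_0^s\sin(s-\tau)\,d\tau}=r(e,e)+\frac s3(\nabla_er)(e,e)+O(s^2).\]
The left-hand side is a weighted average of values of $r$, and it extends continuously to $s=0$. All of the claims follow. For the last one, note that $s$ may have either sign.
\end{proof}

\begin{proposition}\label{evolution of R}
Let $t_0>0$, and let $\varphi$ be a smooth function such that $\varphi\geq R$ near $(\nu,t_0)$ for $t\leq t_0$, with equality at $(\nu,t_0)$. Then at this point
\begin{equation}\label{R inequality}
(\partial_t-\cL)\varphi\leq-\cT\varphi+(\alpha-1)F-\frac{2|\nabla\varphi|_a^2}{\varphi-r_n}.
\end{equation}
The last term is to be omitted if $\varphi=r_n$.
\end{proposition}

\begin{proof}
Choose normal coordinates at $\nu$ whose frame $\{e_k\}$ diagonalizes $r$. We write $\varphi_k=\nabla_k\varphi$ and $N:=\varphi g-r$. By Lemma~\ref{properties of R}, the eigenvalues $N_k=\varphi-r_k$ lie in $[0,\varphi-r_n]$. It therefore suffices to show that $\varphi_k=0$ whenever $N_k=0$, and that
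\begin{equation}\label{sharp R inequality}
(\partial_t-\cL)\varphi\leq-\cT\varphi+(\alpha-1)F-2\sum_{k:\,N_k>0}\frac{a_k\varphi_k^2}{N_k}.
\end{equation}

\emph{Case 1: the supremum in \eqref{definition R} is attained at some $\omega\neq\nu$.} The function
\[Z(\nu,\omega,t):=\langle X(\nu,t),\omega\rangle-h(\omega,t)+\varphi(\nu,t)(1-\langle\nu,\omega\rangle)\]
is nonnegative nearby for $t\leq t_0$, and vanishes at $(\nu,\omega,t_0)$. Set
\[d:=1-\langle\nu,\omega\rangle>0,\qquad\omega_k:=\langle\omega,e_k\rangle.\]
At $\omega$ we use normal coordinates with frame
\[e_k':=e_k-\frac{\omega_k}{d}(\omega-\nu).\]
This is the image of $\{e_k\}$ under the reflection which exchanges $\nu$ and $\omega$. We have
\begin{equation}\label{reflection}
\langle e_m,e_l'\rangle=\delta_{ml}-\frac{\omega_m\omega_l}{d},\qquad\langle\nu,e_l'\rangle=\omega_l.
\end{equation}
Let $r'$ be the matrix of $r(\omega,t_0)$ in this frame, and write $\partial_k$ and $\partial_k'$ for derivatives in the first and second variables.

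We have $\partial_kZ=-N_{km}\omega_m+d\varphi_k$, so at the minimum
\begin{equation}\label{first order}
d\varphi_k=N_k\omega_k\qquad\text{for each }k.
\end{equation}
In particular $\varphi_k=0$ if $N_k=0$. Differentiating again and using the symmetry of $\nabla r$,
\[\partial_k\partial_lZ=\omega_m\nabla_mr_{kl}+(1-d)N_{kl}-\varphi_k\omega_l-\varphi_l\omega_k+d\,\nabla_k\nabla_l\varphi.\]
For the other derivatives we write $Z=\langle c,\omega\rangle+\varphi-h(\omega)$, where $c:=X(\nu)-\varphi\nu$. Since $Z=0$ at the minimum,
\[\partial_k'\partial_l'Z=-\langle c,\omega\rangle\delta_{kl}-\nabla_k\nabla_lh(\omega)=\varphi\delta_{kl}-r'_{kl}.\]
Since $\partial_kc=-N_{km}e_m-\varphi_k\nu$, the identities \eqref{reflection} and \eqref{first order} give
\[\partial_k\partial_l'Z=\langle\partial_kc,e_l'\rangle=-N_{kl}.\]
Finally, $\partial_tX=\Phi\nu+\nabla\Phi$ and $\nabla_m\Phi=a^{kl}\nabla_mr_{kl}$, so
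\[\partial_tZ=(1-d)\Phi(r)+a^{kl}\omega_m\nabla_mr_{kl}-\Phi(r')+d\,\partial_t\varphi.\]

At the minimum we therefore have
\begin{align*}
0&\leq a^{kl}(\partial_k+\partial_k')(\partial_l+\partial_l')Z-\partial_tZ\\
&=d\,\big(\cL\varphi-\partial_t\varphi-a^{kl}N_{kl}+\Phi(r)\big)-2\sum_ka_k\varphi_k\omega_k\\
&\quad+\Phi(r')-\Phi(r)-a^{kl}(r'_{kl}-r_{kl}).
\end{align*}
The last line is nonpositive because $\Phi$ is concave. By \eqref{algebra},
\[-a^{kl}N_{kl}+\Phi(r)=-\cT\varphi+(\alpha-1)F.\]
Dividing by $d$ and using \eqref{first order}, we obtain \eqref{sharp R inequality}.

\emph{Case 2: the supremum is not attained.} Then $\varphi=r_1$ at $(\nu,t_0)$, and $N\geq 0$ nearby for $t\leq t_0$. Hence $\nabla_kN$ vanishes on the null space of $N$, for each $k$. In particular,
\[\varphi_j=\nabla_jr_{11}=\nabla_1r_{1j}\qquad\text{for every }j.\]
If $j\neq1$ and $N_j=0$, then $\varphi_j=-\nabla_1N_{1j}=0$. By Lemma~\ref{properties of R} we also have $\varphi_1=\nabla_1r_{11}=0$.

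Extend $e_1$ to a time-independent vector field $V$ such that, at $\nu$,
\[\nabla_1V=\sum_{j:\,N_j>0}\frac{\varphi_j}{N_j}e_j,\qquad\nabla_kV=0\quad\text{for }k\neq1.\]
The function $N(V,V)$ has a minimum at $(\nu,t_0)$ relative to times $t\leq t_0$. Thus
\begin{align*}
0&\geq(\partial_t-\cL)\big(N(V,V)\big)\\
&=(\partial_t-\cL)N_{11}-4a_1(\nabla_1N)(e_1,\nabla_1V)-2a_1N(\nabla_1V,\nabla_1V)\\
&=(\partial_t-\cL)N_{11}+2a_1\sum_{j:\,N_j>0}\frac{\varphi_j^2}{N_j}.
\end{align*}
We insert \eqref{evolution r}, and use \eqref{second derivative} in the form
\[\ddot\Phi(\nabla_1r,\nabla_1r)\leq2\sum_{j:\,N_j>0}\frac{a_1-a_j}{N_j}\varphi_j^2.\]
The terms containing $a_1$ cancel, and \eqref{sharp R inequality} follows.
\end{proof}

\begin{remark}\label{why nonlocal}
The computation in Case 2 applies equally to a function which touches $r_1$ from above, except that there is then no reason for $\varphi_1$ to vanish. One obtains a gradient term of the form in \eqref{R inequality} only in the directions orthogonal to $e_1$. The argument of the next section needs it in all directions. For the enclosing radius, $\varphi_1=0$ because the osculating ball must lie on one side of the hypersurface.
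\end{remark}

\section{Application of the maximum principle}

In terms of the radii of curvature, \eqref{speed condition} says that $r_n\geq\kappa_\alpha\rho$. We state the results of this section under the assumption that this inequality holds along the solution, since we will use them in this form in Section~\ref{sec all exponents}.

\begin{proposition}\label{monotonicity}
Suppose that $r_n\geq\kappa_\alpha\rho$ on $S^n\times[t_0,t_1]$. Then $\max_{S^n}F(R-\rho)$ is nonincreasing on $[t_0,t_1]$.
\end{proposition}

\begin{proof}
Let $C_0\geq0$ be the value of the maximum at time $t_0$. It suffices to show that $F(R-\rho)\leq C_0$ on $[t_0,t_1]$, since we may then increase $t_0$. Fix $\varepsilon>0$, and define
\[\varphi:=\rho+q,\qquad q:=\frac{C_0+\varepsilon(1+t-t_0)}{F}.\]
We have $\varphi>R$ at time $t_0$. Suppose there is a first time at which $\varphi=R$ at some point. We compute at that point.

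By \eqref{evolution F}, for every $\beta$,
\[(\partial_t-\cL)F^{-\beta}=-\beta F^{-\beta}\cT-\beta(\beta+1)F^{-\beta}|\nabla\log F|_a^2.\]
Applying this with $\beta=1/\alpha$ and $\beta=1$ gives
\[(\partial_t-\cL)\varphi=\frac{\varepsilon}{F}-\Big(\frac\rho\alpha+q\Big)\cT-\Big(\frac{\alpha+1}{\alpha^2}\rho+2q\Big)|\nabla\log F|_a^2.\]
Moreover $\nabla\varphi=-(\rho/\alpha+q)\nabla\log F$, and
\[0<\varphi-r_n\leq q+(1-\kappa_\alpha)\rho=q+\frac{3\alpha-1}{2\alpha^2}\rho.\]
Proposition~\ref{evolution of R} now yields
\begin{equation}\label{at touching point}
\frac{\varepsilon}{F}\leq-\frac{\alpha-1}{\alpha}(\cT\rho-\alpha F)-\frac{P}{q+\frac{3\alpha-1}{2\alpha^2}\rho}\,|\nabla\log F|_a^2,
\end{equation}
where
\[P:=2\Big(\frac\rho\alpha+q\Big)^2-\Big(\frac{\alpha+1}{\alpha^2}\rho+2q\Big)\Big(q+\frac{3\alpha-1}{2\alpha^2}\rho\Big).\]
The coefficients of $q^2$ and $\rho q$ in $P$ vanish, and we are left with
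\[P=\frac{(\alpha-1)^2}{2\alpha^4}\rho^2\geq0.\]
By \eqref{algebra}, the right-hand side of \eqref{at touching point} is thus nonpositive, which is a contradiction. So $R<\varphi$ on $[t_0,t_1]$, and the claim follows on letting $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{Hausdorff}
Suppose that $r_n\geq\kappa_\alpha\rho$ on $S^n\times[t_0,T)$. Then the solution contracts to a point, and $R_+/R_-\to1$ as $t\to T$.
\end{lemma}

\begin{proof}
By Proposition~\ref{monotonicity} and Lemma~\ref{properties of R}, there is a constant $C$ such that
\begin{equation}\label{two sided}
\kappa_\alpha\rho\leq r_n\leq r_1\leq R\leq\rho+C\rho^\alpha
\end{equation}
on $S^n\times[t_0,T)$. Recall that $\rho$ is bounded from above. If it were also bounded away from zero, the solution could be extended past $T$. Hence $\rho_-(t):=\min_{S^n}\rho(\cdot,t)$ tends to zero along a sequence of times approaching $T$. Evaluating \eqref{two sided} at a minimum of $\rho$ gives
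\begin{equation}\label{circumradius}
R_+\leq\rho_-+C\rho_-^\alpha.
\end{equation}
Since $R_+$ is decreasing, it follows that $R_+\to0$. So the solution contracts to a point.

At a given time, place the origin at the circumcentre of $\Omega_t$. Then $h\leq R_+$ and $|\nabla h|\leq R_+$. By \eqref{algebra},
\[\rho_-\leq\fint_{S^n}\frac{\trace r}{n}=\fint_{S^n}h\leq R_+.\]
Together with \eqref{circumradius} and $\alpha>1$, this shows that the mean of $h/R_+$ tends to one. The functions $h/R_+$ are at most one and uniformly Lipschitz, so they converge to one uniformly.
\end{proof}

\section{Convergence to a round point}\label{sec convergence}

\begin{proposition}\label{smooth convergence}
Suppose the solution contracts to a point $p$, and that $R_+/R_-\to1$ as $t\to T$. Suppose also that $r_n\geq c\rho$ on $S^n\times[0,T)$ for some $c>0$. Then the solution converges to a round point.
\end{proposition}

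\begin{proof}
By \eqref{sphere comparison}, $R_\pm/\sigma\to1$. Let $z(t)$ be the centre of a largest ball in $\Omega_t$. Under the flow this ball becomes extinct at a time $t'\leq T$ which satisfies
\[\sigma(t')^{1+\alpha}=\sigma(t)^{1+\alpha}-R_-(t)^{1+\alpha}=o(\sigma(t)^{1+\alpha}).\]
Both $z(t)$ and $p$ lie in the closure of $\Omega_s$ for all $s<t'$. Hence $|z(t)-p|\leq C\sigma(t')=o(\sigma(t))$. Taking $p$ as the origin, we conclude that $h/\sigma\to1$ uniformly.

Now we apply \eqref{Harnack} with $s=\delta(T-t)$. Letting first $t\to T$ and then $\delta\to0$, and using $\sigma'=-\sigma^{-\alpha}$, we find that
\begin{equation}\label{speed converges}
\sigma^\alpha F\to1,\qquad\rho/\sigma\to1
\end{equation}
uniformly as $t\to T$.

We claim that $R/\sigma$ is bounded. Fix $t_0$ close to $T$, and choose $K\geq2$ so that $R<K\sigma$ at time $t_0$. If equality occurs at a first later time, then Proposition~\ref{evolution of R} with $\varphi=K\sigma$, together with \eqref{algebra}, gives
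\[-K\sigma^{-\alpha}\leq-\alpha K\frac{\sigma F}{\rho}+(\alpha-1)F.\]
By \eqref{speed converges} this implies $(\alpha-1)(K-1)\leq\delta K$, where $\delta$ is independent of $K$ and tends to zero as $t_0\to T$. This is impossible if $\delta<(\alpha-1)/2$, and the claim follows.

Since $c\rho\leq r_n\leq r_1\leq R$, the eigenvalues of $r/\sigma$ stay in a compact subset of $(0,\infty)$. The estimates recalled in Section~\ref{sec Gauss}, applied to parabolic rescalings of the solution, bound all derivatives of $h/\sigma$. Hence $h/\sigma\to1$ in $C^\infty(S^n)$.
\end{proof}

Theorem~\ref{main} follows from Proposition~\ref{monotonicity}, Lemma~\ref{Hausdorff} and Proposition~\ref{smooth convergence}.

\section{Large exponents}

From now on $\gamma=H/n$. Note that $r_n\geq\rho/n$ for this speed. In this section $c$ and $C$ denote positive constants which depend only on $n$, and averages are taken over the hypersurface with respect to its area measure.

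Let $M=\partial\Omega$ be closed and strictly convex. We define
\[\ell:=\frac{(n+1)|\Omega|}{|M|},\qquad f:=\frac{\ell H}{n},\qquad\cD:=1-\fint_Mf.\]
Thus $|\Omega|=\cI\,|B_1|\,\ell^{n+1}$. For $x_0\in\mathbb{R}^{n+1}$ we set $\eta(x):=\ell^{-1}\langle x-x_0,\nu(x)\rangle$. The divergence theorem and Minkowski's formula give $\fint\eta=\fint f\eta=1$. Therefore, for every choice of $x_0$,
\begin{equation}\label{Minkowski}
\fint_M(f-1)\eta=0,\qquad\fint_M(f-1)(\eta-1)=\cD.
\end{equation}

The inradius $R_-$ of $\Omega$ satisfies $|\Omega|\leq R_-|M|\leq(n+1)|\Omega|$. Considering the convex hull of a largest inscribed ball and a farthest point, we also have $|\Omega|\geq cR_-^n\diam\Omega$. Hence
\begin{equation}\label{eccentricity}
\frac{\ell}{n+1}\leq R_-\leq\ell,\qquad\diam\Omega\leq C\,\cI\,\ell.
\end{equation}

The inequality $\cD\geq0$ is Minkowski's quadratic inequality. We need a quantitative version, which we extract from Reilly's proof \cite{Reilly}. Estimates of this kind also appear in \cite{Shenfeld_vanHandel}.

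\begin{lemma}\label{stability}
There is a choice of $x_0$ for which
\[\eta\geq\frac{1}{n+1},\qquad\fint_M(\eta-1)^2\leq C\,\cI^5\,\cD.\]
\end{lemma}

\begin{proof}
We scale so that $\ell=1$. There is then a smooth solution of
\[\Delta\phi=n+1\quad\text{in }\Omega,\qquad\langle D\phi,\nu\rangle=1\quad\text{on }M.\]
Since the normal derivative is constant, Reilly's formula reads
\[\int_\Omega\big((\Delta\phi)^2-|D^2\phi|^2\big)=\int_M\big(H+A(\nabla^M\phi,\nabla^M\phi)\big)\geq\int_MH.\]
Let $w:=D\phi-(x-x_0)$, where $x_0$ is chosen so that $\int_\Omega w=0$. We have $|D^2\phi|^2=n+1+|Dw|^2$, so
\[\int_\Omega|Dw|^2\leq n(n+1)|\Omega|-\int_MH=n|M|\,\cD.\]

Let $x_1$ be the centre of a largest inscribed ball. We apply the divergence theorem to $|w|^2(x-x_1)$, followed by the Poincar\'e inequality on convex domains \cite{Payne_Weinberger}. Using \eqref{eccentricity}, this gives
\[\frac{1}{n+1}\int_M|w|^2\leq\int_\Omega\big((n+1)|w|^2+2\diam\Omega\,|w||Dw|\big)\leq C\,\cI^2\int_\Omega|Dw|^2.\]
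Since $\langle w,\nu\rangle=1-\eta$, we conclude that
\begin{equation}\label{L2 estimate}
\fint_M(\eta-1)^2\leq C\,\cI^2\,\cD.
\end{equation}
If $\eta\geq1/2$ on $M$, we are done.

Suppose instead that $\eta<1/2$ somewhere. Let $L$ be the convex hull of $\Omega$ and the unit ball centred at $x_0$. A cap of this ball of height $1/2$ lies outside $\Omega$, so $|L|\geq|\Omega|+c\geq(1+c/\cI)|\Omega|$. The support function of $L$ about $x_0$, evaluated on the normals of $M$, is $\max\{\eta,1\}$. Minkowski's first inequality for mixed volumes \cite{Schneider} therefore gives
\[\Big(\frac{|L|}{|\Omega|}\Big)^{\frac{1}{n+1}}\leq\frac{1}{(n+1)|\Omega|}\int_M\max\{\eta,1\}=1+\fint_M(1-\eta)_+.\]
Hence $\fint(1-\eta)_+\geq c/\cI$, and \eqref{L2 estimate} implies $\cD\geq c\,\cI^{-4}$. In this case we replace $x_0$ by $x_1$. Then $\eta\geq1/(n+1)$ by \eqref{eccentricity}, and
\[\fint_M(\eta-1)^2\leq\fint_M\eta^2\leq\diam\Omega\leq C\,\cI\leq C\,\cI^5\,\cD.\qedhere\]
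\end{proof}

\begin{proposition}\label{Gage}
There is a constant $C_1=C_1(n)$ such that, if $\alpha\geq C_1\cI^5$, then
\[\fint_M(f-1)f^\alpha\geq\frac{\cD}{2n}+\fint_M(f-1)_+^2.\]
\end{proposition}

\begin{proof}
We first note that, for real numbers $f>0$, $\zeta\geq0$ and $\beta\geq1$,
\begin{equation}\label{elementary}
(f-1)(\zeta-f^\beta)\leq\frac{(\zeta-1)^2}{\beta}.
\end{equation}
Indeed, the left-hand side is positive only if $s:=f^\beta$ lies strictly between $1$ and $\zeta$. If $1<s<\zeta$, we use $f-1\leq(s-1)/\beta$. If $\zeta<s<1$, we use
\[1-f\leq\frac1\beta\log\frac1s\leq\frac{1-s}{\beta s},\qquad\frac{s-\zeta}{s}\leq1-\zeta.\]

Choose $x_0$ as in Lemma~\ref{stability}, and set $\zeta:=\eta+\frac1n(\eta-1)$. Then $\zeta\geq0$, and $\fint(f-1)\zeta=\cD/n$ by \eqref{Minkowski}. We apply \eqref{elementary} with $\beta=\alpha-1$. If $C_1$ is large, this gives
\[\fint_M(f-1)f^{\alpha-1}\geq\frac{\cD}{n}-\frac{4}{\alpha-1}\fint_M(\eta-1)^2\geq\frac{\cD}{2n}.\]
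The claim follows, since $(f-1)f^\alpha=(f-1)f^{\alpha-1}+(f-1)^2f^{\alpha-1}$.
\end{proof}

\begin{remark}
The exponent in Proposition~\ref{Gage} cannot be chosen independently of the shape. On a very long capped cylinder $S^{n-1}\times[0,L]$, the function $f$ is close to $1-n^{-2}$ away from the caps. For fixed $\alpha$ the integral of $(f-1)f^\alpha$ is then negative.
\end{remark}

We now prove Theorem~\ref{large}. Suppose that $\alpha\geq C_1(2\,\cI(\Omega_0))^5$. By Schulze's theorem \cite{Schulze_point}, the solution remains strictly convex and contracts to a point at time $T$. We have
\[\frac{d}{dt}|\Omega_t|=-\int_{M_t}F,\qquad\frac{d}{dt}|M_t|=-\int_{M_t}HF,\qquad F=(f/\ell)^\alpha,\]
and hence
\[\frac{d}{dt}\log\cI(\Omega_t)=-\frac{n(n+1)}{\ell^{1+\alpha}}\fint_{M_t}(f-1)f^\alpha.\]
By Proposition~\ref{Gage}, the right-hand side is nonpositive as long as $\cI(\Omega_t)\leq2\,\cI(\Omega_0)$. So $\cI(\Omega_t)$ is nonincreasing on $[0,T)$.

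By \eqref{eccentricity} and \eqref{sphere comparison} we have $\ell\leq(n+1)\sigma$, so $\int_0^T\ell^{-1-\alpha}\,dt=\infty$. Since $\cI\geq1$, there are times $t_j\to T$ at which $\fint(f-1)f^\alpha\to0$. Proposition~\ref{Gage} shows that along this sequence
\[\fint_{M_{t_j}}|f-1|=\cD+2\fint_{M_{t_j}}(f-1)_+\to0.\]

By \eqref{eccentricity}, after translating and passing to a subsequence, the bodies $\ell(t_j)^{-1}\Omega_{t_j}$ converge to a convex body with nonempty interior. Locally their boundaries are graphs of uniformly Lipschitz convex functions, whose gradients converge almost everywhere. Their mean curvatures converge to $n$ in $L^1$. The boundary of the limit is thus locally a Lipschitz weak solution of the equation $H=n$. It is therefore smooth, and by Alexandrov's theorem it is a sphere.

It follows that $\cI(\Omega_{t_j})\to1$, and by monotonicity $\cI(\Omega_t)\to1$ as $t\to T$. By \eqref{eccentricity} and the equality case of the isoperimetric inequality, $R_+/R_-\to1$. Proposition~\ref{smooth convergence} now completes the proof of Theorem~\ref{large}.

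\section{Hypersurfaces with nearly optimal isoperimetric ratio}\label{sec all exponents}

It remains to prove Corollary~\ref{all exponents}. Suppose it is false. Then there are exponents $\beta_j>1$ and strictly convex bodies $\Omega_0^j$, with $\cI(\Omega_0^j)\to1$, whose evolutions with exponent $\beta_j$ do not converge to round points. By Corollary~\ref{mean curvature} and Theorem~\ref{large}, the $\beta_j$ lie in a compact subset of $(1,\infty)$. We may therefore assume that $\beta_j\to\alpha>1$ and, after scaling and translating, that $\Omega_0^j$ converges to the unit ball.

Let $b(t)=(1-(1+\alpha)t)^{1/(1+\alpha)}$ for $0<t<1/(1+\alpha)$. The solutions exist until they contract to points \cite{Schulze_point}. Comparison with spheres thus shows that their support functions converge locally uniformly to $b(t)$. Letting $j\to\infty$ and then $s\to0$ in \eqref{Harnack}, we see that their speeds converge locally uniformly to $b(t)^{-\alpha}$.

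On compact subintervals, the mean curvature of $M_t^j$ is therefore bounded above and below by positive constants. By convexity the second fundamental form is bounded too. In local graph coordinates, the speed then solves a linear uniformly parabolic equation with bounded coefficients. By the Krylov--Safonov estimate it is uniformly H\"older continuous. The Schauder estimates for the prescribed mean curvature equation now show that, at any fixed time $t_0\in(0,1/(1+\alpha))$, the hypersurfaces $M^j_{t_0}$ converge to a sphere in $C^2$. By Lemma~\ref{properties of R},
\[C_j:=\max_{M_{t_0}^j}F(R-\rho)\to0.\]

Consider a time interval starting at $t_0$ on which the $j$-th solution satisfies $r_n\geq\kappa_{\beta_j}\rho$. Since $\max\rho$ is nonincreasing, Proposition~\ref{monotonicity} gives
\[r_1\leq R\leq\rho\,(1+C_j\rho^{\beta_j-1})\leq(1+o(1))\rho\]
on this interval, where $o(1)\to0$ as $j\to\infty$, independently of the interval. Since $n/\rho=\sum_i1/r_i$, this implies $r_n\geq(1-o(1))\rho$. On the other hand $\kappa_{\beta_j}\to\kappa_\alpha<1$. By continuity, for large $j$ the inequality $r_n>\kappa_{\beta_j}\rho$ persists from $t_0$ until the maximal time. Lemma~\ref{Hausdorff} and Proposition~\ref{smooth convergence} then show that the $j$-th solution converges to a round point. This contradiction proves Corollary~\ref{all exponents}.

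\end{document}
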